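\documentclass[12pt,reqno]{amsart}

\usepackage[letterpaper,textwidth=6.9in,textheight=9.6in,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\bK}{\mathbf K}
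\newcommand{\bL}{\mathbf L}
\newcommand{\cA}{\mathcal A}

\title{Many-body Blaschke--Santal\'o inequalities in convex order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K_1,\ldots,K_k,L_1,\ldots,L_m\subset\R^n$ be measurable sets of finite volume. We prove that, for every even convex function $\Psi$ on $k\times m$ matrices, the integral
\[
 \int_{K_1\times\cdots\times K_k}\int_{L_1\times\cdots\times L_m}
 \Psi\bigl((\ip{x_i}{y_j})_{i,j}\bigr)\dd y\dd x
\]
is smallest, for given volumes, when all the sets are centered balls. The same holds for the symplectic Gram matrix of a single family of sets; there both the interaction graph and its signs are arbitrary. All equality cases are determined for strictly convex $\Psi$. The Blaschke--Santal\'o inequality and Grothendieck's inequality are both consequences.

We also prove a sharp noncommutative inequality: among sets of real matrices with $|\tr(X_1\cdots X_k)|\le1$, Schatten balls have the largest volume product. The proofs move the sets simultaneously, by optimal transport along an isotropic subspace.
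\end{abstract}

\maketitle

\section{Introduction and main results}

For an origin-symmetric convex body $K\subset\R^n$, let $K^\circ$ be the set of all $y$ such that $\ip xy\le1$ for every $x\in K$. Blaschke \cite{Blaschke} and Santal\'o \cite{Santalo} proved that
\[
 |K|\,|K^\circ|\le|B^n|^2 .
\]
In other words, among pairs of symmetric sets of given volumes, the largest value of $\ip xy$ is smallest for two balls.

The aim of this paper is to prove such a comparison for any number of sets, and not only for the maximum of one interaction. We compare the joint distribution of all the interactions.

The study of many-body versions was begun by Kolesnikov and Werner \cite{KW}, in connection with Wasserstein barycenters. Kalantzopoulos and Saroglou \cite{KS} gave the problem a geometric form. They also proposed a family of $j$-Santal\'o conjectures, $2\le j\le k$, and proved the case $j=k$; see also Kolesnikov \cite{Kol}. The case $j=2$ was settled by Chen, Li, Xi and Xu, using multi-marginal transport and maximal spacelike graphs.

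\begin{known}[\cite{CLXX}]\label{thm:A}
If origin-symmetric measurable sets $K_1,\ldots,K_k\subset\R^n$ of finite volume satisfy $\sum_{i<j}\ip{x_i}{x_j}\le\binom k2$ for all $x_i\in K_i$, then $\prod_i|K_i|\le|B^n|^k$.
\end{known}

This theorem concerns the maximum of a single interaction with positive coefficients. General quadratic interactions are covered by the Gaussian saturation theorems of Nakamura--Tsuji \cite{NT} and Courtade--Wang \cite{CW}. The extremizers there are Gaussian functions, and those theorems do not yield sharp statements for sets in this generality.

For two sets much more is known. Lutwak and Zhang \cite{LZ} showed that balls minimize $\int_K\int_L|\ip xy|^p$ for every $p\ge1$, and the Blaschke--Santal\'o inequality is the limit $p\to\infty$. Later extensions allow several points on one side of the pairing; see \cite{CG,CFPP,HLPRY,Haddad}. It is natural to ask whether many-body inequalities are also endpoints of rearrangement inequalities, whether the interactions may have arbitrary signs, and whether the variables need to commute. We answer these questions in three settings.

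Write $K^*$ for the closed centered ball with the same volume as $K$. Put $\bK=K_1\times\cdots\times K_k$ and $\bK^*=K_1^*\times\cdots\times K_k^*$, and define $\bL$, $\bL^*$ in the same way. For $x\in(\R^n)^k$ and $y\in(\R^n)^m$ let
\[
 G(x,y)=\bigl(\ip{x_i}{y_j}\bigr)_{i\le k,\,j\le m}\in\R^{k\times m}.
\]

\begin{theorem}[Euclidean many-body inequality]\label{thm:gram}
Let $n,k,m\ge1$, and let $K_1,\ldots,K_k,L_1,\ldots,L_m\subset\R^n$ be measurable sets of positive finite volume. For every even convex function $\Psi:\R^{k\times m}\to[0,\infty)$,
\begin{equation}\label{eq:gram}
 \int_{\bK\times\bL}\Psi\bigl(G(x,y)\bigr)\dd x\dd y
 \ge\int_{\bK^*\times\bL^*}\Psi\bigl(G(x,y)\bigr)\dd x\dd y .
\end{equation}
If $\Psi$ is strictly convex, equality holds if and only if there is $A\in\mathrm{SL}(n)$ such that, up to null sets,
\[
 K_i=AK_i^*,\qquad L_j=A^{-\top}L_j^*\qquad\text{for all }i,j.
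\]
If all the $L_j$ are origin-symmetric, the assumption that $\Psi$ is even can be dropped.
\end{theorem}

Thus, for symmetric sets, the Gram matrix of independent uniform points is smallest in the convex order when the sets are balls. For example, take $\Psi(G)=\exp\sum q_{ij}G_{ij}$. Then balls minimize the partition function of every spin system on a bipartite graph, at every temperature and for every choice of real couplings.

In even dimension, polarity may equally well be defined by the symplectic form $\omega(x,y)=\ip{Jx}{y}$, where $J$ is the standard complex structure of $\R^{2n}$. For this form no bipartite structure is needed. Put
\[
 \Omega(x)=\bigl(\omega(x_i,x_j)\bigr)_{i<j}\in\R^{\binom k2}.
\]

\begin{theorem}[Symplectic many-body inequality]\label{thm:symp}
Let $n\ge1$, $k\ge2$, and let $K_1,\ldots,K_k\subset\R^{2n}$ be measurable sets of positive finite volume. For every even convex function $\Psi:\R^{\binom k2}\to[0,\infty)$,
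\begin{equation}\label{eq:symp}
 \int_{\bK}\Psi\bigl(\Omega(x)\bigr)\dd x\ge\int_{\bK^*}\Psi\bigl(\Omega(x)\bigr)\dd x .
\end{equation}
If $\Psi$ is strictly convex, equality holds if and only if, up to null sets,
\begin{enumerate}[label=\textup{(\roman*)}]
\item for $k=2$: $K_1=AK_1^*$ and $K_2=JA^{-\top}K_2^*$ for some $A\in\mathrm{SL}(2n)$;
\item for $k\ge3$: $K_i=SK_i^*$ for all $i$, with one linear symplectic map $S$.
\end{enumerate}
\end{theorem}

As with Theorem~\ref{thm:A}, the equality case changes when a third body is added. Here the invariance group drops from the special linear group to the symplectic group.

Passing to maxima gives Blaschke--Santal\'o inequalities for arbitrary coefficients.

\begin{corollary}\label{cor:sup}
For sets as in Theorems~\ref{thm:gram} and~\ref{thm:symp}, respectively, and for all real $q_{ij}$,
\begin{align}
 \sup_{\bK\times\bL}\Bigl|\sum_{i,j}q_{ij}\ip{x_i}{y_j}\Bigr|
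 &\ge\max_{\bK^*\times\bL^*}\Bigl|\sum_{i,j}q_{ij}\ip{x_i}{y_j}\Bigr|,\label{eq:supgram}\\
 \sup_{\bK}\Bigl|\sum_{i<j}q_{ij}\,\omega(x_i,x_j)\Bigr|
 &\ge\max_{\bK^*}\Bigl|\sum_{i<j}q_{ij}\,\omega(x_i,x_j)\Bigr|.\label{eq:supsymp}
\end{align}
In particular, let $c_k=\frac k2\cot\frac{\pi}{2k}$. If $K_1,\ldots,K_k\subset\R^{2n}$ satisfy
\begin{equation}\label{eq:polygon}
 \Bigl|\sum_{i<j}\omega(x_i,x_j)\Bigr|\le c_k\qquad\forall\,x_i\in K_i,
\end{equation}
then $\prod_i|K_i|\le|B^{2n}|^k$. Unit balls satisfy \eqref{eq:polygon}, so this bound is sharp.
\end{corollary}

For $k=m=1$, inequality \eqref{eq:supgram} is the Blaschke--Santal\'o inequality. When all the sets are cubes, it is a form of Grothendieck's inequality; see Remark~\ref{rem:groth}.

Our third result is noncommutative. Let $\cA=M_{n_1}(\R)\oplus\cdots\oplus M_{n_r}(\R)$ be an algebra of block-diagonal matrices with the Hilbert--Schmidt inner product. Let $\|X\|_k$ be the $\ell_k$-norm of the singular values of $X$, and let $B_k(\cA)$ be the unit ball of this Schatten norm.

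\begin{theorem}[Noncommutative many-body inequality]\label{thm:nc}
Let $k\ge2$, and let $K_1,\ldots,K_k\subset\cA$ be measurable sets of finite volume such that
\begin{equation}\label{eq:trace}
 |\tr(X_1X_2\cdots X_k)|\le1\qquad\forall\,X_i\in K_i .
\end{equation}
Then
\[
 \prod_{i=1}^k|K_i|\le|B_k(\cA)|^k .
\]
The sets $K_1=\cdots=K_k=B_k(\cA)$ satisfy \eqref{eq:trace} and give equality.
\end{theorem}

The commutative case $n_1=\cdots=n_r=1$ is the case $j=k$ of the $j$-Santal\'o conjecture, proved in \cite{KS}. All three theorems have functional forms. Below, $f^*$ is the symmetric decreasing rearrangement of $f$.

\begin{theorem}[Functional inequalities]\label{thm:funct}
Let all functions be non-negative and integrable.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $\Psi$ as in Theorems~\ref{thm:gram} and~\ref{thm:symp}, respectively, the integrals
\[
 \int\Psi(G(x,y))\prod_if_i(x_i)\prod_jg_j(y_j)\dd x\dd y,
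 \qquad
 \int\Psi(\Omega(x))\prod_if_i(x_i)\dd x
\]
do not increase when all the $f_i,g_j$ are replaced by $f_i^*,g_j^*$.
\item Let either $E=\R^{2n}$, $M=c_k^{-1}\sum_{i<j}\omega(x_i,x_j)$ and $V(u)=|u|^2$, or $E=\cA$, $M=\tr(x_1\cdots x_k)$ and $V(u)=\|u\|_k^k$. If $\rho:[0,\infty)\to[0,\infty)$ is non-increasing and $\prod_if_i(x_i)\le\rho(|M(x)|)$ on $E^k$, then
\[
 \prod_{i=1}^k\int_Ef_i\le\left(\int_E\rho\bigl(V(u)\bigr)^{1/k}\dd u\right)^k .
\]
\end{enumerate}
\end{theorem}

We should say plainly what is not proved. Theorem~\ref{thm:gram} requires a bipartite interaction, so it does not contain Theorem~\ref{thm:A} for $k\ge3$. Some restriction is unavoidable once signs are allowed (Remark~\ref{rem:fail}). The $j$-Santal\'o conjecture for $2<j<k$ is not settled here. In Corollary~\ref{cor:sup} and Theorem~\ref{thm:nc} we prove sharpness, but we do not classify all extremizers.

Let us describe the proof. In each setting the interaction $M$, which is $G$, $\Omega$ or the trace, admits many orthogonal involutions $R=(R_1,\ldots,R_k)$ with two properties:
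\[
 M\circ R=-M,\qquad M\text{ is affine along }N_R=\prod_i\ker(R_i+I).
\]
The second property holds because $N_R$ is isotropic: the product of two displacements in $N_R$ vanishes. We transport each set onto its reflection $R_iK_i$, moving mass only in the directions of $\ker(R_i+I)$, and we stop halfway. By the two properties, the integral of $\Psi\circ M$ does not increase. By McCann's displacement convexity, the halfway measure still has density at most one. A minimizer of the second moment must therefore be invariant under all these involutions, and the invariant problem can be solved explicitly.

The closest earlier argument is the proof of the Blaschke--Santal\'o inequality by Ball \cite{Ball} and Meyer--Pajor \cite{MP}, where a body is symmetrized along a line and its polar along the orthogonal hyperplane. That step is applied to one pair of bodies at a time in \cite{KS,Kol}. Symmetrization with higher-dimensional fibers in spaces of matrices appears in \cite{HLPRY,Haddad}. The convexity of integrals along such deformations goes back to Busemann \cite{Busemann} and Groemer \cite{Groemer}, and their Steiner argument already gives \eqref{eq:symp} in the plane. The use of densities bounded by one is as in Paouris--Pivovarov \cite{PP}. What we add is the simultaneous motion of both families along an isotropic subspace, with the mass of each set preserved. This makes it possible to compare whole distributions.

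Section~\ref{sec:prelim} collects the tools, and Section~\ref{sec:transport} proves the symmetrization principle. The inequalities in Theorems~\ref{thm:gram} and~\ref{thm:symp}, and Corollary~\ref{cor:sup}, are derived in Section~\ref{sec:proof}. Section~\ref{sec:eq} treats equality. Theorems~\ref{thm:nc} and~\ref{thm:funct} are proved in Sections~\ref{sec:nc} and~\ref{sec:funct}.

\section{Preliminaries}\label{sec:prelim}

All vector spaces are finite-dimensional and Euclidean. We write $|\cdot|$ both for the norm and for Lebesgue measure, and $B^n$ for the unit ball of $\R^n$. We use three classical results.

\begin{theorem}[McCann \cite{McCann}; see also {\cite[Corollary~19.5]{Villani}}]\label{thm:mccann}
Let $\mu_0,\mu_1$ be compactly supported probability measures on a Euclidean space, with densities at most $c$. If $(X,X')$ is their optimal coupling for the quadratic cost, then the law of $(X+X')/2$ has density at most $c$.
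\end{theorem}

\begin{theorem}[Strassen \cite{Strassen}]\label{thm:strassen}
Let $U,W$ be integrable random vectors such that $\E\Phi(U)\le\E\Phi(W)$ for every real-valued convex function $\Phi$. Then they can be realized on one probability space so that $\E[W\mid U]=U$.
\end{theorem}

\begin{theorem}[Pr\'ekopa--Leindler; see \cite{Gardner}]\label{thm:PL}
Let $h,h_1,\ldots,h_k\ge0$ be measurable on $\R^N$. If $\prod_ih_i(t_i)^{1/k}\le h(\frac1k\sum_it_i)$ for all $t_1,\ldots,t_k$, then $\prod_i(\int h_i)^{1/k}\le\int h$.
\end{theorem}

The next lemma solves our problem for radial densities.

\begin{lemma}\label{lem:radial}
Let $F:(\R^d)^k\to\R$ be continuous and convex in each of its $k$ variables. Let $g_i:\R^d\to[0,1]$ be radial with bounded support, and let $B_i$ be the centered ball of volume $\int g_i$. Then
\[
 \int F(x)\prod_ig_i(x_i)\dd x\ge\int_{B_1\times\cdots\times B_k}F(x)\dd x .
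\]
\end{lemma}

\begin{proof}
It suffices to replace the densities one at a time. The function $h(x_1)=\int F\prod_{i\ge2}g_i\dd x_2\cdots\mathrm dx_k$ is convex. The mean $\bar h(t)$ of $h(t\theta)$ over unit vectors $\theta$ is even and convex in $t$, hence non-decreasing for $t\ge0$. If $t_1$ is the radius of $B_1$, then
\[
 \int h\,(g_1-\1_{B_1})=\int\bigl(\bar h(|x|)-\bar h(t_1)\bigr)\bigl(g_1-\1_{B_1}\bigr)(x)\dd x\ge0,
\]
because the two factors have the same sign.
\end{proof}

For the equality cases we need the following standard fact about second moments. For a set $K\subset\R^d$ of positive finite volume and finite second moment, put
\[
 \Sigma_K=\frac1{|K|}\int_Kxx^\top\dd x,\qquad P_K=(\det\Sigma_K)^{-1/d}\,\Sigma_K .
\]

\begin{lemma}\label{lem:moment}
Let $K,L\subset\R^d$ have positive finite volume, and suppose that
\begin{equation}\label{eq:moment}
 \int_K\int_L\ip xy^2\dd y\dd x=\int_{K^*}\int_{L^*}\ip xy^2\dd y\dd x .
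\end{equation}
Then $K$ and $L$ have finite second moments and $P_L=P_K^{-1}$. Moreover, $K=P_K^{1/2}K^*$ and $L=P_L^{1/2}L^*$ up to null sets.
\end{lemma}

\begin{proof}
Since $|L|>0$, there is $c>0$ with $\int_L\ip xy^2\dd y\ge c|x|^2$ for all $x$. So $K$ has a finite second moment, and likewise $L$.

The set $K'=P_K^{-1/2}K$ has volume $|K|$, and $\Sigma_{K'}=(\det\Sigma_K)^{1/d}I$. We have $\int_{K'}|x|^2\ge\int_{K^*}|x|^2$, with equality only if $K'=K^*$ up to a null set. Hence $\det\Sigma_K\ge\det\Sigma_{K^*}$, with equality only if $K=P_K^{1/2}K^*$. By the arithmetic--geometric mean inequality,
\[
 \tr(\Sigma_K\Sigma_L)\ge d\,(\det\Sigma_K\det\Sigma_L)^{1/d}
 \ge d\,(\det\Sigma_{K^*}\det\Sigma_{L^*})^{1/d}=\tr(\Sigma_{K^*}\Sigma_{L^*}).
\]
By \eqref{eq:moment} the two ends are equal. Equality in the first step means that $\Sigma_K\Sigma_L$ is a multiple of the identity, that is, $P_L=P_K^{-1}$. Equality in the second step gives the remaining assertions.
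\end{proof}

\section{Optimal transport along isotropic subspaces}\label{sec:transport}

We first construct a displacement midpoint between a measure and its reflection, with all displacements confined to a given subspace.

\begin{lemma}\label{lem:midpoint}
Let $R$ be an orthogonal involution of a Euclidean space $E$, and let $N=\ker(R+I)$. Let $\mu$ be a compactly supported probability measure on $E$ with density at most $c$. Then there is a coupling $(X,X')$ of $\mu$ and $R_\#\mu$ such that
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $X-X'\in N$ almost surely;
\item the law of $(X+X')/2$ has density at most $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $N^\perp$. For $\lambda>0$, let $\pi_\lambda$ be the optimal coupling of $\mu$ and $R_\#\mu$ for the cost
\[
 |x-x'|^2+\lambda|\Pi(x-x')|^2 .
\]
This is the quadratic cost of another Euclidean structure on $E$, whose volume is a constant multiple of the original one. By Theorem~\ref{thm:mccann}, the image $\nu_\lambda$ of $\pi_\lambda$ under $(x,x')\mapsto(x+x')/2$ has density at most $c$.

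Suppose that $\mu$ is supported in the centered ball of radius $T$. Since $x-Rx\in N$ for every $x$, the coupling $(I,R)_\#\mu$ has cost at most $4T^2$. Therefore
\[
 \int|\Pi(x-x')|^2\dd\pi_\lambda\le\frac{4T^2}{\lambda}.
\]
Let $\pi$ be a weak limit point of $\pi_\lambda$ as $\lambda\to\infty$. It is a coupling of $\mu$ and $R_\#\mu$, and it satisfies (1). The bound $\nu_\lambda(U)\le c|U|$ for open sets $U$ passes to the weak limit. This gives (2).
\end{proof}

Now let $E_1,\ldots,E_k$ be Euclidean spaces, and let $F:E_1\times\cdots\times E_k\to\R$ be continuous. Let $R=(R_1,\ldots,R_k)$, where each $R_i$ is an orthogonal involution of $E_i$, possibly the identity. We call $R$ \emph{admissible for $F$} if
\begin{equation}\label{eq:admissible}
 F\circ R=F,\qquad\text{and }v\mapsto F(x+v)\text{ is convex on }N_R=\prod_i\ker(R_i+I)\text{ for every }x .
\end{equation}
This holds for $F=\Psi\circ M$ whenever $\Psi$ is even and convex, $M\circ R=-M$, and $M$ is affine along $N_R$.

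\begin{proposition}[Symmetrization principle]\label{prop:principle}
Let $K_i\subset E_i$ be bounded measurable sets of positive volume. There are functions $g_i:E_i\to[0,1]$ with bounded support such that
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\int g_i=|K_i|$ for every $i$;
\item $\int F(x)\prod_ig_i(x_i)\dd x\le\int_{\bK}F(x)\dd x$;
\item $g_i\circ R_i=g_i$ almost everywhere, for every $i$ and every $R$ admissible for $F$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose closed centered balls $D_i\supset K_i$. Let $\mathcal C$ be the set of tuples $g=(g_1,\ldots,g_k)$ of measurable functions $g_i:D_i\to[0,1]$, extended by zero, that satisfy (1) and (2). It contains $(\1_{K_1},\ldots,\1_{K_k})$.

On $\prod_iD_i$, the function $F$ is a uniform limit of finite sums of products of continuous functions of the separate variables. Hence $g\mapsto\int F\prod_ig_i$ is continuous for the product of the weak$^*$ topologies on the unit balls of the spaces $L^\infty(D_i)$. So $\mathcal C$ is compact. Choose $g\in\mathcal C$ minimizing
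\[
 \mathcal M(g)=\sum_{i=1}^k\frac1{|K_i|}\int|x|^2g_i(x)\dd x .
\]

Let $R$ be admissible. Apply Lemma~\ref{lem:midpoint} to each measure $\mu_i=|K_i|^{-1}g_i\dd x$ with $c=|K_i|^{-1}$, and take the resulting pairs $(X_i,X_i')$ independent of each other. The law of $(X_i+X_i')/2$ is $|K_i|^{-1}\tilde g_i\dd x$, where $0\le\tilde g_i\le1$ and $\tilde g_i$ is supported in $D_i$.

Put $X=(X_i)$ and $X'=(X_i')$. Then $X-X'\in N_R$, and $RX'$ has the same law as $X$. By \eqref{eq:admissible},
\[
 \E F\Bigl(\frac{X+X'}2\Bigr)\le\frac12\E F(X)+\frac12\E F(X')
 =\frac12\E F(X)+\frac12\E F(RX')=\E F(X).
\]
Thus $\tilde g\in\mathcal C$. Since $\E|X_i'|^2=\E|X_i|^2$, the parallelogram identity gives
\[
 \mathcal M(\tilde g)=\mathcal M(g)-\frac14\sum_{i=1}^k\E|X_i-X_i'|^2 .
\]
By the choice of $g$, we have $X_i=X_i'$ almost surely. Hence $(R_i)_\#\mu_i=\mu_i$, which is (3).
\end{proof}

\begin{remark}\label{rem:group}
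For $g\in L^1(E)$, the maps $U\in\mathrm O(E)$ with $g\circ U=g$ almost everywhere form a closed subgroup. The function $g$ agrees almost everywhere with its average over this subgroup. In particular, if the subgroup is transitive on the unit sphere, then $g$ may be taken radial.
\end{remark}

\section{Proof of the geometric inequalities}\label{sec:proof}

We may assume that all the sets are bounded. Indeed, in general we intersect them with the ball of radius $T$. This does not increase the left-hand sides of \eqref{eq:gram} and \eqref{eq:symp}, because $\Psi\ge0$. The right-hand sides converge to the original ones as $T\to\infty$.

\begin{proof}[Proof of \eqref{eq:gram}]
Let $F=\Psi\circ G$. Fix a unit vector $u\in\R^n$ and let $\sigma=I-2uu^\top$. Define
\[
 R(x,y)=(\sigma x_1,\ldots,\sigma x_k,-\sigma y_1,\ldots,-\sigma y_m).
\]
Then $G\circ R=-G$ and $N_R=(\R u)^k\times(u^\perp)^m$. For $(v,w)\in N_R$ we have $\ip{v_i}{w_j}=0$ for all $i,j$. Hence
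\[
 G(x+v,y+w)=G(x,y)+G(v,y)+G(x,w)
\]
is affine in $(v,w)$, and $R$ is admissible for $F$. The involution that acts by $-\sigma$ on the $x_i$ and by $\sigma$ on the $y_j$ is admissible for the same reason.

Consequently each of the $k+m$ functions given by Proposition~\ref{prop:principle} is invariant under all reflections. They are radial by Remark~\ref{rem:group}. Since $G$ is affine in each variable, $F$ is convex in each variable. Now \eqref{eq:gram} follows from Proposition~\ref{prop:principle}(2) and Lemma~\ref{lem:radial}.

If all the $L_j$ are origin-symmetric, the substitution $y\mapsto-y$ shows that neither side of \eqref{eq:gram} changes when $\Psi$ is replaced by its even part. The even part is convex, and it is strictly convex if $\Psi$ is. This proves the last assertion of Theorem~\ref{thm:gram}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:symp}]
Let $F=\Psi\circ\Omega$. For a Lagrangian subspace $\Lambda\subset\R^{2n}$ we have $\Lambda^\perp=J\Lambda$, which is also Lagrangian. Let $\sigma_\Lambda$ be $-I$ on $\Lambda$ and $I$ on $J\Lambda$, and put $R=(\sigma_\Lambda,\ldots,\sigma_\Lambda)$. The form $\omega$ vanishes on $\Lambda$ and on $J\Lambda$. It follows that $\Omega\circ R=-\Omega$, and that for $v\in N_R=\Lambda^k$,
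\[
 \omega(x_i+v_i,x_j+v_j)=\omega(x_i,x_j)+\omega(v_i,x_j)+\omega(x_i,v_j).
\]
So $R$ is admissible for $F$.

The maps $\sigma_\Lambda$ act transitively on the unit sphere. Indeed, if $a,b$ are unit vectors, then
\[
 \omega\bigl(a-b,J(a+b)\bigr)=\ip{a-b}{a+b}=0 .
\]
Hence some Lagrangian subspace $\Lambda$ contains both $a-b$ and $J(a+b)$. Then $\sigma_\Lambda$ reverses $a-b$ and fixes $a+b$, so $\sigma_\Lambda a=b$.

The functions given by Proposition~\ref{prop:principle} are therefore radial. Since $\Omega$ is affine in each variable, Lemma~\ref{lem:radial} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sup}]
Let $C$ be the left-hand side of \eqref{eq:supgram}, and assume that $C<\infty$. Apply \eqref{eq:gram} to $\Psi(G)=(|\sum q_{ij}G_{ij}|-C)_+$. The integral over $\bK\times\bL$ vanishes. So the continuous function $\Psi\circ G$ vanishes on $\bK^*\times\bL^*$, which is \eqref{eq:supgram}. The proof of \eqref{eq:supsymp} is the same.

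Suppose now that \eqref{eq:polygon} holds, and let $r_i$ be the radius of $K_i^*$. Fix a unit vector $e$ and put
\[
 z_j=r_j\Bigl(\cos\frac{\pi j}k\,e+\sin\frac{\pi j}k\,Je\Bigr)\in K_j^* .
\]
For $i<j$ we have $\omega(z_i,z_j)=w_{ij}r_ir_j$, where $w_{ij}=\sin\frac{\pi|j-i|}{k}>0$. For each fixed $i$,
\[
 \sum_{j\ne i}w_{ij}=\sum_{l=1}^{k-1}\sin\frac{\pi l}k=\cot\frac\pi{2k}=\frac{2c_k}{k}.
\]
By \eqref{eq:supsymp} and the weighted arithmetic--geometric mean inequality,
\[
 c_k\ge\sum_{i<j}w_{ij}r_ir_j\ge c_k\Bigl(\prod_ir_i\Bigr)^{2/k}.
\]
Hence $\prod_i|K_i|\le|B^{2n}|^k$.

It remains to check \eqref{eq:polygon} for unit balls. The skew-symmetric matrix $Q=(\sgn(j-i))_{i,j}$ has the eigenvectors $(\zeta^j)_j$ with $\zeta^k=-1$, and the corresponding eigenvalues are $(1+\zeta)/(1-\zeta)$. Its operator norm is therefore $\cot\frac\pi{2k}$. Thus
\[
 \Bigl|\sum_{i<j}\omega(x_i,x_j)\Bigr|=\frac12\Bigl|\sum_{i,j}Q_{ij}\ip{Jx_i}{x_j}\Bigr|
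 \le\frac12\cot\frac\pi{2k}\sum_i|x_i|^2\le c_k
\]
whenever all $|x_i|\le1$.
\end{proof}

\begin{remark}[Grothendieck's inequality]\label{rem:groth}
Take $K_i=L_j=[-1,1]^n$ in \eqref{eq:supgram}. The left-hand side splits over the $n$ coordinates, and the balls have radius $2|B^n|^{-1/n}$. We obtain
\[
 \max_{u_i,v_j\in B^n}\sum_{i,j}q_{ij}\ip{u_i}{v_j}
 \le\frac n4|B^n|^{2/n}\max_{\varepsilon_i,\delta_j=\pm1}\sum_{i,j}q_{ij}\varepsilon_i\delta_j .
\]
The left-hand side is constant for $n\ge k+m$, and $\frac n4|B^n|^{2/n}\to\pi e/2$. This is Grothendieck's inequality \cite{Groth} with constant $\pi e/2$. That constant is not the best known; the point is that the inequality follows from a sharp comparison of volumes.
\end{remark}

\begin{remark}\label{rem:fail}
For Euclidean interactions with arbitrary signs, the bipartite structure cannot simply be removed. Suppose that
\[
 \sup_{\bK}\sum_{i<j}q_{ij}\ip{x_i}{x_j}\ge\max_{\bK^*}\sum_{i<j}q_{ij}\ip{x_i}{x_j}
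\]
held for all $n$, all real $q_{ij}$ and all symmetric convex bodies. The argument of Remark~\ref{rem:groth} would then bound the Grothendieck constant of the complete graph on $k$ vertices by $\pi e/2$. But that constant is of order $\log k$, by Alon, Makarychev, Makarychev and Naor \cite{AMMN}. Theorem~\ref{thm:symp} shows that the symplectic form has no such obstruction.
\end{remark}

\section{Geometric equality cases}\label{sec:eq}

Let $\Psi$ be even and strictly convex, and suppose that equality holds in \eqref{eq:gram} or in \eqref{eq:symp}. Let $Z$ be the value of $G$, respectively $\Omega$, at independent uniform points of the given sets. Let $Z^*$ be the corresponding random vector for the balls. Let $\varepsilon$ be an independent uniform sign.

For any convex function $\Phi$, the function $\frac12(\Phi(z)+\Phi(-z))-\Phi(0)$ is even, convex and non-negative. The inequalities of Section~\ref{sec:proof} therefore give
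\[
 \E\Phi(\varepsilon Z^*)\le\E\Phi(\varepsilon Z).
\]
The function $\Psi$ has its unique minimum at the origin, so it grows at least linearly. Since $\E\Psi(Z)=\E\Psi(Z^*)<\infty$, the vector $Z$ is integrable. By Theorem~\ref{thm:strassen}, there are copies $U$ of $\varepsilon Z^*$ and $W$ of $\varepsilon Z$ with $\E[W\mid U]=U$. We have $\E\Psi(W)=\E\Psi(U)$, so the conditional Jensen inequality is an equality. Strict convexity forces $W=U$ almost surely. In particular,
\begin{equation}\label{eq:entries}
 \text{each entry of $Z$ has the same second moment as the corresponding entry of $Z^*$.}
\end{equation}

\begin{proof}[Equality in Theorem~\ref{thm:gram}]
By \eqref{eq:entries}, Lemma~\ref{lem:moment} applies to every pair $(K_i,L_j)$. Hence all the $P_{K_i}$ are equal to one matrix $P$, and all the $P_{L_j}$ are equal to $P^{-1}$. With $A=P^{1/2}$ we get $K_i=AK_i^*$ and $L_j=A^{-\top}L_j^*$ up to null sets. Conversely, such sets give equality, because $\ip{Ax}{A^{-\top}y}=\ip xy$ and $\det A=1$.
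\end{proof}

\begin{proof}[Equality in Theorem~\ref{thm:symp}]
By \eqref{eq:entries}, Lemma~\ref{lem:moment} applies to $(JK_i,K_j)$ for all $i\ne j$. Write $P_i=P_{K_i}$. Then $K_i=P_i^{1/2}K_i^*$ up to null sets, and
\begin{equation}\label{eq:PiPj}
 P_j=JP_i^{-1}J^{-1}\qquad(i\ne j).
\end{equation}
If $k=2$, put $A=P_1^{1/2}$. Then $P_2^{1/2}=JA^{-1}J^{-1}$, which gives (i).

Let $k\ge3$. Comparing any two indices with a third one in \eqref{eq:PiPj}, we see that all the $P_i$ are equal to one matrix $P$, and that $P=JP^{-1}J^{-1}$. Its positive square root $S$ satisfies $S=JS^{-1}J^{-1}$, that is, $S^\top JS=J$. This gives (ii).

Conversely, the sets in (ii) give equality because $S$ preserves $\omega$ and volume. The sets in (i) give equality because $\omega(Ax,JA^{-\top}y)=\omega(x,Jy)$ and $J$ preserves centered balls.
\end{proof}

\section{The noncommutative inequality}\label{sec:nc}

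Let $\mathcal O=\mathrm O(n_1)\times\cdots\times\mathrm O(n_r)\subset\cA$. We call a subset of $\cA$ \emph{bi-invariant} if it is invariant under left and right multiplication by $\mathcal O$. We first reduce Theorem~\ref{thm:nc} to such sets.

\begin{lemma}\label{lem:biinv}
Let $K_1,\ldots,K_k\subset\cA$ be bounded measurable sets of positive volume satisfying \eqref{eq:trace}. Then there are compact bi-invariant sets $A_1,\ldots,A_k$ that satisfy \eqref{eq:trace} and have $|A_i|\ge|K_i|$.
\end{lemma}

\begin{proof}
Put $F(X_1,\ldots,X_k)=(|\tr(X_1\cdots X_k)|-1)_+$, and read indices modulo $k$. Let $P\in\cA$ be an orthogonal projection of rank one, and let $\sigma=I-2P$. Fix $i$, and let $R$ act by
\[
 X_i\mapsto X_i\sigma,\qquad X_{i+1}\mapsto-\sigma X_{i+1},
\]
and by the identity on the other variables. This changes the sign of the trace. The two nontrivial factors of $N_R$ are $\{V:VP=V\}$ and $\{W:PW=0\}$. For such matrices $VW=VPW=0$. Hence
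\[
 (X_i+V)(X_{i+1}+W)=X_iX_{i+1}+VX_{i+1}+X_iW
\]
is affine in $(V,W)$. By cyclicity, the trace is affine along $N_R$, and so $R$ is admissible for $F$.

The involution $X_i\mapsto-X_i\sigma$, $X_{i+1}\mapsto\sigma X_{i+1}$ is also admissible. In this case $VP=0$ and $PW=W$, so again $VW=0$.

Let $g_i$ be given by Proposition~\ref{prop:principle}, and let $A_i$ be the support of the measure $g_i\dd X$. The reflections $\sigma$ generate $\mathcal O$, so $A_i$ is bi-invariant. Since $g_i\le1$, we have $|A_i|\ge\int g_i=|K_i|$. Finally,
\[
 0\le\int F\prod_ig_i\le\int_{\bK}F=0 .
\]
As $F$ is continuous and non-negative, it vanishes on the support $A_1\times\cdots\times A_k$ of the product measure. This is \eqref{eq:trace} for the sets $A_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nc}]
We may assume that the sets have positive volume and, by truncation, that they are bounded. Let $A_i$ be as in Lemma~\ref{lem:biinv}.

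Put $N=n_1+\cdots+n_r$. Let $\mathcal W\subset\R^N$ be the open convex cone of vectors $t$ whose coordinates decrease strictly within each block. For $t\in\R^N$ put $D(t)=\diag(e^{t_1},\ldots,e^{t_N})\in\cA$. The Jacobian formula for the singular value decomposition (see \cite{SR}) shows that every bi-invariant Borel set $A$ satisfies
\begin{equation}\label{eq:svd}
 |A|=\int_{\mathcal W}\1_A\bigl(D(t)\bigr)w(t)\dd t,
 \qquad
 w(t)=c\,e^{t_1+\cdots+t_N}\prod_{a<b}\bigl(e^{2t_a}-e^{2t_b}\bigr).
\end{equation}
Here $c>0$ depends only on $\cA$, and the product runs over pairs of indices in the same block. Since
\[
 e^{2t_a}-e^{2t_b}=2e^{t_a+t_b}\sinh(t_a-t_b)
\]
and $\log\sinh$ is concave on $(0,\infty)$, the function $w$ is log-concave on $\mathcal W$.

Let $t^{(i)}\in\mathcal W$ with $D(t^{(i)})\in A_i$, and put $\bar t=\frac1k\sum_it^{(i)}\in\mathcal W$. By \eqref{eq:trace},
\[
 \|D(\bar t\,)\|_k^k=\sum_{a=1}^Ne^{k\bar t_a}=\tr\bigl(D(t^{(1)})\cdots D(t^{(k)})\bigr)\le1 .
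\]
Thus Theorem~\ref{thm:PL} applies to the functions $h_i=\1_{A_i}(D(\cdot))\,w$ and $h=\1_{B_k(\cA)}(D(\cdot))\,w$, extended by zero outside $\mathcal W$. By \eqref{eq:svd},
\[
 \prod_i|K_i|\le\prod_i|A_i|\le|B_k(\cA)|^k .
\]
The last assertion of the theorem is H\"older's inequality $|\tr(X_1\cdots X_k)|\le\prod_i\|X_i\|_k$.
\end{proof}

\section{The functional inequalities}\label{sec:funct}

\begin{proof}[Proof of Theorem~\ref{thm:funct}]
(i) Write $f_i=\int_0^\infty\1_{\{f_i>t\}}\dd t$, and similarly for $g_j$. The set $\{f^*>t\}$ agrees with $\{f>t\}^*$ up to a null set. The assertion therefore follows from \eqref{eq:gram} and \eqref{eq:symp} by Tonelli's theorem.

(ii) We follow the level-set argument of \cite[Proposition~4.1]{KS}. Let $d=\dim E$ and $B=\{V\le1\}$. Both $M$ and $V$ are homogeneous of the same degree $p$, where $p=2$ in the first case and $p=k$ in the second. By Corollary~\ref{cor:sup} or Theorem~\ref{thm:nc}, and by scaling, sets of finite volume satisfy
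\begin{equation}\label{eq:scaled}
 |M|\le\tau\ \text{ on }\bK
 \quad\Longrightarrow\quad
 \prod_i|K_i|^{1/k}\le\tau^{d/p}|B| .
\end{equation}
The case $\tau=0$ is obtained by passing to the limit.

For $t>0$ put
\[
 \phi_i(t)=|\{f_i>t\}|,\qquad
 \tau(t)=\sup\{s\ge0:\rho(s)>t^k\},
\]
with $\sup\varnothing=0$. Since $\rho$ is non-increasing,
\[
 \phi(t):=\bigl|\{u:\rho(V(u))^{1/k}>t\}\bigr|=\tau(t)^{d/p}|B| .
\]
Let $t_1,\ldots,t_k>0$ and $t=(t_1\cdots t_k)^{1/k}$. On $\prod_i\{f_i>t_i\}$ we have $\rho(|M|)>t^k$, and hence $|M|\le\tau(t)$. By \eqref{eq:scaled},
\[
 \prod_i\phi_i(t_i)^{1/k}\le\phi(t).
\]
Apply Theorem~\ref{thm:PL} on $\R$ to the functions $e^s\phi_i(e^s)$ and $e^s\phi(e^s)$. Together with the layer-cake formula, this gives
\[
 \prod_i\Bigl(\int_Ef_i\Bigr)^{1/k}=\prod_i\Bigl(\int_0^\infty\phi_i\Bigr)^{1/k}
 \le\int_0^\infty\phi=\int_E\rho\bigl(V(u)\bigr)^{1/k}\dd u . \qedhere
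\]
\end{proof}

\end{document}
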